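\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}

\title[Global rigidity in three dimensions]{Global rigidity in three dimensions, matroid connectivity and a polynomial-time algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that generic global rigidity in $\R^3$ can be decided in deterministic polynomial time. The algorithm rests on a three-dimensional counterpart of the Jackson--Jord\'an theorem. A graph $G$ with at least five vertices, none isolated, is globally rigid in $\R^3$ if and only if $G\neq K_{5,5}$ and the rigidity matroid of $G+F$ is connected after contracting $F$, for every set $F$ of at most five pairs on four vertices. Necessity follows from Cruickshank's theorem on nondegenerate stresses. For sufficiency we determine the structure of the edge-maximal graphs that are not globally rigid. The criterion also finds the maximal globally rigid subgraphs in polynomial time.
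\end{abstract}

\maketitle

\section*{Statement on the use of artificial intelligence}

The new results and the text of this paper were produced by an AI system. The proofs have not been refereed or formally verified.

\section{Introduction and statement of main results}

A graph is globally rigid in $\R^d$ if the edge lengths of a generic realisation determine it up to congruence. Hendrickson \cite{Hen} showed that such a graph, if it has at least $d+2$ vertices, is $(d+1)$-connected and stays rigid when any edge is deleted. Jackson and Jord\'an \cite{JJ} proved the converse in the plane. Equivalently, a graph on at least four vertices is globally rigid in $\R^2$ exactly when it is $3$-connected and its rigidity matroid is connected, and this can be tested in polynomial time.

In $\R^3$ Hendrickson's conditions are not sufficient. Connelly \cite{Con91} found the counterexample $K_{5,5}$, and Jord\'an, Kir\'aly and Tanigawa \cite{JKT} found infinitely many others. Garamv\"olgyi, Gortler and Jord\'an \cite{GGJ} proved that connectivity of the rigidity matroid is necessary in every dimension, but adding this condition still does not suffice. The stress criterion of \cite{Con05,GHT} gives a randomised algorithm. Characterising global rigidity in $\R^3$ is among the main open problems in the survey \cite{CJJT}.

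For ordinary rigidity in $\R^3$ the corresponding questions were settled very recently. Jackson and Tanigawa \cite{JT26} proved Graver's maximality conjecture, which together with \cite{CJT} gives a good characterisation, and a deterministic polynomial-time algorithm followed in \cite{Alg}. For global rigidity, Cruickshank \cite{Cru} proved Whiteley's vertex splitting conjecture and showed that globally rigid graphs have nondegenerate stresses. We show that a matroidal consequence of nondegeneracy characterises global rigidity in $\R^3$, with one exception. This reduces global rigidity to polynomially many rigidity tests.

\subsection{Frameworks and stresses}

Graphs are finite and simple, and rigidity refers to $\R^3$ unless stated otherwise. We write $N(v)$ for the neighbourhood of $v$, and call $v$ \emph{simplicial} if $N(v)$ is a clique. A realisation $p:V(G)\to\R^3$ is \emph{generic} if its coordinates are algebraically independent over $\Q$. Realisations are \emph{equivalent} if their edge lengths agree, and \emph{congruent} if all their distances agree.

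Put $P_i=(p_i,1)\in\R^4$. A \emph{dependency} on a vertex set $X$ is a vector $c$ supported on $X$ with $\sum c_iP_i=0$. A \emph{stress} of $(G,p)$ is a symmetric matrix $\Omega$ whose rows are dependencies and which vanishes on nonadjacent pairs of distinct vertices.

A \emph{field} $h$ assigns a linear form $h_i$ on $\R^4$ to each vertex. Its \emph{strain matrix} is
\[
 \eps(h)_{ij}=h_i(P_j)+h_j(P_i).
\]
It is a \emph{motion} of $(G,p)$ if $\eps(h)$ vanishes on the diagonal and on the edges. These are the usual infinitesimal motions, a velocity $\dot p_i$ corresponding to $h_i(x,1)=\dot p_i\cdot(x-p_i)$. The \emph{trivial} motions are $h_i=L(P_i,\cdot)$ with $L$ skew-symmetric. At a generic realisation, the dimension of the space of motions modulo trivial motions is the number of \emph{degrees of freedom} of $G$. The graph is \emph{rigid} if this number is zero. A pair of vertices is \emph{linked} if no motion strains it. We write $\cR(G)$ for the generic rigidity matroid and $r(G)$ for its rank. The circuits of $\cR(G)$ are the minimal edge supports of nonzero stresses.

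Realisations called $p$ are generic unless stated otherwise. A rational identity concerning motions or stresses that holds at one generic realisation holds at all of them, and at all nearby realisations. Motions and stresses at a generic realisation extend to smooth local families.

\begin{theorem}[\cite{Con05,GHT}]\label{thm:GHT}
Let $G$ have $n\geq5$ vertices and let $p$ be generic. Then $(G,p)$ is globally rigid if and only if it has a stress of rank $n-4$, and this depends only on $G$. Every stress of $(G,p)$ is a stress of every equivalent realisation.
\end{theorem}

The next theorem is the case $d=3$ of a conjecture of Jord\'an and Tanigawa \cite{JT19}.

\begin{theorem}[{\cite[Theorem~1.4]{Cru}}]\label{thm:Cru}
Let $G$ be globally rigid and $p$ generic. There is a stress $\Omega$ with the following property. If $X_1,X_2,X_3$ are disjoint nonempty subsets of $N(v)$ that do not cover $N(v)$, then the three vectors $\sum_{i\in X_k}\Omega_{vi}(p_i-p_v)$ are linearly independent.
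\end{theorem}

We also use that $K_{5,5}$ is a rigid circuit \cite{BR}, and that coning takes graphs that are rigid or globally rigid in $\R^2$ to graphs with the same property in $\R^3$ \cite{Whi,CW}.

\subsection{Main results}

Call a set $F$ of vertex pairs a \emph{test set} if it has at most five members and these involve at most four vertices. The pairs need not be edges, and $F$ may be empty.

\begin{theorem}\label{thm:criterion}
Let $G$ be a graph with at least five vertices, none of them isolated. Then $G$ is globally rigid in $\R^3$ if and only if $G\neq K_{5,5}$ and the matroid $\cR(G+F)/F$ is connected for every test set $F$.
\end{theorem}

The case $F=\varnothing$ is the necessary condition of \cite{GGJ}, and separators of size three are detected by taking $F$ to be a triangle. There are only $O(n^4)$ test sets, which leads to our main result.

\begin{theorem}\label{thm:algorithm}
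There is a deterministic polynomial-time algorithm that decides whether a graph is globally rigid in $\R^3$, and lists its maximal globally rigid subgraphs on at least five vertices.
\end{theorem}

\begin{proof}
Rigidity can be decided in deterministic polynomial time by \cite{Alg}. To compute $r(G)$, start from the complete graph and delete nonedges of $G$ one at a time as long as rigidity is preserved. The number of nonedges left is $3|V(G)|-6-r(G)$. The components of a matroid can be read from the fundamental circuits of one basis. Hence the criterion of Theorem~\ref{thm:criterion} can be tested in polynomial time. A graph on at most four vertices is globally rigid exactly when it is complete.

For the second task keep a list of subgraphs without isolated vertices, starting from the one spanned by $E(G)$. Discard copies of $K_{5,5}$ and members with fewer than ten edges. If a member $J$ is not globally rigid, find a test set $F$ and a separation $(E_1,E_2)$ of $\cR(J+F)/F$. Replace $J$ by the two graphs with edge sets $E_k\cup(F\cap E(J))$.

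Let $J_0\subseteq J$ be globally rigid on at least five vertices, and let $F_0$ consist of the pairs of $F$ within $V(J_0)$. Each stress of $J_0+F_0$ is a sum of stresses on $E_1\cup F$ and $E_2\cup F$. The summands vanish at vertices outside $J_0$, since these meet at most three pairs of $F$. So the separation restricts to $\cR(J_0+F_0)/F_0$, where it is trivial by Theorem~\ref{thm:criterion}. Thus $J_0$ lies in one of the two new graphs, and the maximal members of the final list are the required subgraphs. Each new graph is smaller than $J$, and the sum of $|E(J)|-5$ over the list never increases. Hence there are at most $|E(G)|^2$ replacements.
\end{proof}

Sufficiency in Theorem~\ref{thm:criterion} comes from a structure theorem. A graph on at least five vertices is \emph{critical} if it is not globally rigid, but becomes so when any edge is added. A graph is \emph{sparse} if, for every vertex $v$ and all distinct maximal cliques $X_1,\dots,X_t$ of size at least four containing $v$, where $t\geq1$,
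\begin{equation}\label{eq:sparse}
 \pi:=\sum_k|X_k-v|-\Bigl|\bigcup_k(X_k-v)\Bigr|\ \leq\ \frac{3t-3}{2}.
\end{equation}
In particular, two maximal cliques of a sparse graph share at most two vertices. A sparse graph is \emph{tame} if every stress of every induced subgraph is a sum of stresses supported on cliques of that subgraph. A \emph{fold} is a union of two complete graphs, each on at least four vertices, that share exactly three vertices. We call tame graphs and folds \emph{decomposable}.

\begin{theorem}\label{thm:structure}
Every critical graph is decomposable or isomorphic to $K_{5,5}$.
\end{theorem}

Tame graphs are modelled on the clique covers of \cite{CJT}. However, the proofs of Theorems~\ref{thm:criterion} and~\ref{thm:structure} do not use \cite{CJT,JT26,Alg}.

Section~\ref{sec:setup} gives the common setup. Section~\ref{sec:forbidden} excludes three kinds of motion space. Section~\ref{sec:structure} proves Theorem~\ref{thm:structure} by analysing the vertices of low degree in a smallest counterexample. Section~\ref{sec:criterion} deduces Theorem~\ref{thm:criterion}.

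\section{Critical graphs and clique decompositions}\label{sec:setup}

\subsection{Common setup}

Write $\Omega\circ\delta$ for the entrywise product of two matrices and $\langle\Omega,\delta\rangle$ for the sum of its entries. For a stress $\Omega$ and a field $h$ put $(\Omega h)_i=\sum_j\Omega_{ij}h_j$. Then $\langle\Omega,\eps(h)\rangle=0$. Row $i$ of the matrix product $\Omega\eps(h)$ vanishes exactly when $(\Omega h)_i=0$. We say that $\Omega$ \emph{annihilates} $h$ if $\Omega h=0$.

The first lemma is a variant of the differentiation argument in \cite[Section~3]{Cru}.

\begin{lemma}\label{lem:diff}
Let $\Omega$ be a stress of the complete graph at $p$, and let $i$ be a vertex. Let $h(p')$ be a smooth family of fields, where $p'$ is near $p$ and differs from it only at $i$. Suppose that $\langle\Omega,\eps(h(p'))\rangle=0$ for all $p'$, with the strain computed at $p'$, and that row $i$ of $\Omega\circ\eps(h(p))$ has sum zero. Then $(\Omega h(p))_i=0$.
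\end{lemma}

\begin{proof}
Differentiate $\sum_{j,k}\Omega_{jk}h_j(P'_k)=0$. The terms containing derivatives of $h$ cancel by equilibrium, so $(\Omega h)_i$ vanishes on $\R^3\times\{0\}$. Its value at $P_i$ is the given row sum.
\end{proof}

In particular, every stress of a graph annihilates every motion of that graph. The next lemma expresses the linearity of the Gauss fibres used in \cite{GHT}. Let $K(G,p)\subseteq\R^{V(G)}$ be the common kernel of all stresses.

\begin{lemma}\label{lem:product}
If $f,f'\in K(G,p)$, there is $g:V(G)\to\R^3$ with coordinate functions in $K(G,p)$ such that $(f_i-f_j)(f'_i-f'_j)=(p_i-p_j)\cdot(g_i-g_j)$ for every edge $ij$.
\end{lemma}

\begin{proof}
The left side is orthogonal to every stress, so some $g$ solves the equations. Vary $p$ with velocity $\dot p$, and extend $f,f'$ and a stress $\Omega$ smoothly, keeping $f,f'$ in the common kernel. Differentiating $f^T\Omega f'=0$ gives $f^T\dot\Omega f'=0$, that is, $\operatorname{tr}(g^T\dot\Omega p)=0$. Since $\dot\Omega p=-\Omega\dot p$ and $\dot p$ is arbitrary, $\Omega g=0$.
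\end{proof}

Let $N$ be a set of five vertices of a graph $H$, with dependency $\lambda\neq0$. Call $N$ \emph{affine in $H$} if every motion of $H$ satisfies $\sum\lambda_ih_i=0$ and some motion is nontrivial on $N$. After subtracting a trivial motion we then have
\[
 h_i=Q(P_i,\cdot)\qquad(i\in N),
\]
where $Q$ is a symmetric form whose quadric contains these five points. A common neighbour $y$ of $N$ has $h_y=-Q(P_y,\cdot)$, so it lies on the same quadric. These are the motions studied by Bolker and Roth \cite{BR}.

Let $H+v$ be obtained by joining a new vertex $v$ to $N$. It has a stress with row $\lambda$ at $v$ exactly when $\sum\lambda_ih_i(P_v)=0$ for all motions of $H$. Since $p_v$ is generic, this is equivalent to $\sum\lambda_ih_i=0$ for all motions of $H$.

\begin{lemma}\label{lem:affine}
Let $N$ be affine in $H$, and extend each motion $h$ of $H$ to a field by $h_v=-Q(P_v,\cdot)$. Every stress $\Omega$ of $H+v$ has $\Omega_{vv}=0$ and annihilates these fields. Moreover, $H+v$ is not globally rigid.
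\end{lemma}

\begin{proof}
The matrix $\eps(h)$ vanishes on all edges, and on the diagonal except for the entry $-2Q(P_v,P_v)$. Taking $Q\neq0$, the identity $\langle\Omega,\eps(h)\rangle=0$ gives $\Omega_{vv}=0$. Lemma~\ref{lem:diff} now gives $\Omega h=0$. If $\Omega$ had corank four, then $h_i$ would be a linear function of $P_i$. This would give $Q(P_v,\cdot)=-Q(P_v,\cdot)$, and hence $Q=0$.
\end{proof}

\subsection{Critical graphs}

Let $G$ be critical. It is rigid, since otherwise we could add an unlinked pair and contradict Hendrickson's theorem. Every generic $p$ has an equivalent, noncongruent realisation $q$. As $G$ is rigid, $q$ is congruent to a generic realisation. Put $\delta_{ij}=\|q_i-q_j\|^2-\|p_i-p_j\|^2$. For all such $p,q$ and all $i\neq j$, criticality gives
\begin{equation}\label{eq:critical}
 \delta_{ij}=0\quad\Longleftrightarrow\quad ij\in E(G).
\end{equation}
In particular, globally rigid induced subgraphs are complete. Every stress satisfies
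\begin{equation}\label{eq:delta}
 \Omega\circ\delta=0,\qquad\Omega\delta=0.
\end{equation}
Indeed, $\Omega$ kills $\mathbf1$, $p$ and $q$, so each column of $\Omega\delta$ equals $\Omega\psi$, where $\psi_i=\|q_i\|^2-\|p_i\|^2$. The diagonal of $\Omega\delta$ is zero because $\Omega\circ\delta=0$.

The following lemma combines ideas of Tanigawa \cite{Tan} and of Jord\'an and Vill\'anyi \cite{JV}.

\begin{lemma}\label{lem:collapse}
Let $G$ be critical and let $C$ induce a connected subgraph. Suppose that the set $W$ of neighbours of $C$ outside $C$ has at least four vertices, and that all its pairs are linked in $G-C$. Then $W$ is a clique.
\end{lemma}

\begin{proof}
Fix $p$ on $G-C$. The equivalent realisations of $G-C$ induce finitely many congruence classes on $W$. Let $q$ represent one of them, other than that of $p$. We claim that the equations
\begin{equation}\label{eq:attach}
 \|x'-q_i\|^2=\|x-p_i\|^2\qquad(i\in W)
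\end{equation}
have no solution $x'$ when $x$ lies outside a proper algebraic set. Choose four vertices on which $q$ and $p$ are not congruent. If $q$ has a nonzero dependency $c$ there, then \eqref{eq:attach} implies $\sum c_i(\|x-p_i\|^2-\|q_i\|^2)=0$, which is a nontrivial condition on $x$. Otherwise the differences of the four equations determine $x'=T(x)$ as an affine function of $x$. The four equations cannot then hold identically, since $x=p_j$ would give $T(p_j)=q_j$ and hence congruence.

Choose $x$ outside these finitely many sets, and place $C$ generically and very close to $x$. In any equivalent realisation of $G$, the set $C$ has small diameter. By compactness, that realisation is congruent to $p$ on $W$. Now apply \eqref{eq:critical}.
\end{proof}

\subsection{Counting and localisation}

A \emph{body} is a maximal clique with at least five vertices. Let $t(v)$ be the number of bodies containing $v$. Summing over these bodies $X$, define
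\[
 \varphi(v)=\deg v-\sum_X(|X|-4),\qquad
 \mu(v)=\varphi(v)+\sum_X\Bigl(3-\frac{12}{|X|}\Bigr)\ \geq\ \varphi(v)+\frac35\,t(v).
\]
These weights are in the spirit of the rank contributions of \cite{Vil,JJV}. The stresses supported on a body $X$ form a space of dimension $\binom{|X|-3}{2}$, and
\begin{equation}\label{eq:sum}
 \sum_v\mu(v)=2|E|-2\sum_{X\text{ a body}}\binom{|X|-3}{2}.
\end{equation}
Induced subgraphs of a tame graph $\Gamma$ are tame. Hence, with weights computed in $\Gamma[U]$,
\begin{equation}\label{eq:count}
 \sum_{v\in U}\mu(v)\leq2r(\Gamma[U])\leq6|U|-12\qquad(|U|\geq3).
\end{equation}

In a sparse graph, take $t$ maximal cliques of size at least four through $v$, including all bodies through $v$. Let $b$ count the edges at $v$ lying in none of them. Then $\varphi(v)=b+3t-\pi$, so \eqref{eq:sparse} gives
\begin{equation}\label{eq:phi}
 \varphi(v)\geq b+3\quad(t=1),\qquad\varphi(v)\geq b+5\quad(t=2),\qquad\varphi(v)\geq b+6\quad(t\geq3).
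\end{equation}
Thus $\mu(v)\geq6$ if $v$ lies in two bodies, or in three maximal cliques of size at least four.

\begin{lemma}\label{lem:local}
In a sparse graph, let $c_X$ be a dependency on each maximal clique $X$ containing $v$. If $\sum c_X$ is supported on $v$ and at most five other vertices, then at most one $c_X$ is nonzero.
\end{lemma}

\begin{proof}
Suppose that $t\geq2$ of them are nonzero. Each has at least four support vertices other than $v$, and all but five such vertices occur in at least two supports. Hence $4t\leq5+2\pi$. This contradicts \eqref{eq:sparse}, which gives $\pi\leq1$ when $t=2$.
\end{proof}

A symmetric matrix is \emph{balanced} if its diagonal and its row sums are zero. The support of a nonzero balanced matrix is a graph of minimum degree at least two, on at least four vertices.

\begin{lemma}\label{lem:direct}
Let $\Gamma$ be decomposable, and let $X$ range over its maximal cliques.
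\begin{enumerate}
\item If dependencies $c_X$ on $X$ sum to zero, then all are zero. Every stress is uniquely a sum $\Omega=\sum\Omega_X$ of stresses supported on the cliques $X$.
\item If balanced matrices $m_X$ supported on $X$ sum to zero, then all are zero.
\item If $\Gamma$ is tame and $\sum m_X$ is nonzero and supported on a set $T$ of four vertices, then $T$ is a clique.
\end{enumerate}
\end{lemma}

\begin{proof}
For a fold, the common triangle carries no dependency and no balanced matrix. It also resolves every equilibrium load on its three vertices, so every stress splits. This proves (1) and (2) for folds.

Let $\Gamma$ be tame. In (1), let $U$ be the union of the supports. Every vertex of $\Gamma[U]$ lies in two bodies, so \eqref{eq:count} forces $U=\varnothing$. Uniqueness of the $\Omega_X$ follows by considering rows.

In (2) and (3), again let $U$ be the union of the supports, and put $T=\varnothing$ in (2). A vertex $v\in U\setminus T$ lies in two support pairs of some $m_X$. These are cancelled by two further cliques, which are distinct because maximal cliques share at most two vertices. So $\mu(v)\geq6$ in $\Gamma[U]$, which proves (2). In (3), the vertices of $T$ have $\mu\geq3$, and \eqref{eq:count} forces equality. Each of them therefore lies in only one maximal clique of $\Gamma[U]$ of size at least four. The support of $\sum m_X$ is a connected graph on $T$, so these cliques coincide.
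\end{proof}

The next lemma plays the role of the gluing theorem in \cite{Gar}.

\begin{lemma}[Localisation]\label{lem:localise}
Let $\Omega=\sum\Omega_X$ be a stress of a decomposable graph, and let $\delta$ be a symmetric matrix such that every $\Omega_X\circ\delta$ has zero diagonal. Suppose that all nonzero rows of $\Omega\delta$ and of $\Omega\circ\delta$ are indexed by one maximal clique $Y$. Then $\Omega_X\circ\delta=0$ for all $X\neq Y$. If $\Omega\circ\delta=0$, this also holds for $X=Y$.
\end{lemma}

\begin{proof}
The columns of $\Omega_X\delta$ are dependencies on $X$, and those of $\Omega\delta$ are dependencies on $Y$. By Lemma~\ref{lem:direct}(1), $\Omega_X\delta=0$ for $X\neq Y$. The diagonal of this equation says that $\Omega_X\circ\delta$ is balanced. The sum of these matrices is $\Omega\circ\delta-\Omega_Y\circ\delta$, which is supported on $Y$. Apply Lemma~\ref{lem:direct}(2).
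\end{proof}

\section{Forbidden spaces of motions}\label{sec:forbidden}

Call a critical graph \emph{exceptional} if it is neither decomposable nor $K_{5,5}$. In this section and the next we suppose that exceptional graphs exist, and let $n$ be their least order.

\subsection{Motions of an edge relative to a triangle}

Let $H$ contain an edge $A=\{a_1,a_2\}$ and a disjoint triangle $B$. Define
\[
 M(H;A,B)=\{(h_{a_1},h_{a_2}):h\text{ is a motion of $H$ vanishing on }B\}.
\]
Let $D$ be the two-dimensional space of linear forms vanishing at $P_{a_1}$ and $P_{a_2}$. The elements of $D\times D$ are the motions of the edge whose velocities are perpendicular to it. A \emph{pin} is a subspace $\{(d_1\nu,d_2\nu):\nu\in D\}$ with $d_1d_2\neq0$. It consists of the rotations about one point of the line through $A$, other than its two vertices.

\begin{lemma}\label{lem:contact}
If $M(H;A,B)\subseteq D\times D$, then $\dim M(H;A,B)\leq2$.
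\end{lemma}

\begin{proof}
Near $p$, the equivalent realisations that agree with $p$ on $B$ form a manifold whose tangent vectors are the motions vanishing on $B$. The $1$-form $(p_{a_2}-p_{a_1})\cdot dp_{a_1}$ vanishes on this manifold. So does its exterior derivative, which pairs two velocity assignments $\xi,\xi'$ to $\xi_{a_2}\cdot\xi'_{a_1}-\xi'_{a_2}\cdot\xi_{a_1}$. This alternating form is nondegenerate on the four-dimensional space $D\times D$.
\end{proof}

\begin{lemma}\label{lem:pin}
If $H$ has fewer than $n$ vertices and $M=M(H;A,B)$ has dimension at most three, then $M$ contains no pin.
\end{lemma}

\begin{proof}
Take a counterexample with fewest vertices. Two distinct pins span $D\times D$, so the pin is unique and $d_1/d_2$ is a rational function of $p$. Call a motion a \emph{pin motion} if it vanishes on $B$ and its restriction to $A$ lies in the pin. Each of the six pairs between $A$ and $B$ is strained by a pin motion, so none is an edge. Let $H^+$ be obtained by adding them.

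For a stress $\Omega$ of $H^+$ put $\Phi_k=\sum_{b\in B}\Omega_{a_kb}P_b$. By linear duality, a motion $(h_1,h_2)$ of the edge $A$ belongs to $M$ exactly when $h_1(\Phi_1)+h_2(\Phi_2)=0$ for every stress. Use bars for classes modulo the span of $P_{a_1},P_{a_2}$. The pin gives
\begin{equation}\label{eq:parallel}
 d_1\bar\Phi_1+d_2\bar\Phi_2=0.
\end{equation}
Moreover, $\bar\Phi_2$ takes every value in the two-dimensional quotient. Otherwise some nonzero $\nu\in D$ would vanish on all $\Phi_1$ and $\Phi_2$. Then $M$ would be the three-dimensional sum of the pin and $\R\nu\times\R\nu$, contrary to Lemma~\ref{lem:contact}.

Suppose first that $H^+$ is globally rigid. We use the radial deformation of \cite[Lemma~4.1]{Cru}. Since $\bar\Phi_1$ is not always zero, $a_1$ has a neighbour $j\notin A\cup B$. Choose a stress $\Omega$ of corank four with $\bar P_j\wedge\bar\Phi_2\neq0$. Let $c$ be a nonzero dependency on $B\cup\{a_1,j\}$, and solve $\Omega\eta=c$ with $\eta_{a_1}=0$. Let $e$ be the coordinate vector of $a_1$. Then
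\[
 \Omega'=\Omega+\tau(ce^T+ec^T)+\tau^2(\eta\cdot c)ee^T
\]
is a stress of $H^+$ at the points $P_i'=P_i-\tau\eta_iP_{a_1}$. This deformation fixes the span of $P_{a_1},P_{a_2}$, fixes $\bar\Phi_2$, and changes $\bar\Phi_1$ by $-\tau c_j\bar P_j$. So $\bar\Phi_1\wedge\bar\Phi_2\neq0$ for small $\tau\neq0$. Rescaling the $P_i'$ to have last coordinate one, and the stress accordingly, preserves this inequality. But \eqref{eq:parallel} makes the wedge product zero for all stresses at all realisations near $p$, a contradiction.

Otherwise $H^+$ lies in a critical graph on the same vertex set. This graph contains a triangle, so it is decomposable. Let $Y$ be its maximal clique containing $A\cup B$. Take a stress $\Omega$ of $H^+$, a form $\nu\in D$ vanishing on $\Phi_1$ and $\Phi_2$, and any pin motion $h$ with restriction $(d_1\nu,d_2\nu)$. When a vertex $i\notin A\cup B$ is moved, $h$ extends to a family of pin motions with the same $\nu$. Along this family
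\[
 \langle\Omega,\eps(h)\rangle=2d_1\nu(\Phi_1)+2d_2\nu(\Phi_2)=0.
\]
Lemma~\ref{lem:diff} gives $(\Omega h)_i=0$. Lemma~\ref{lem:localise} then gives $\Omega_X\circ\eps(h)=0$ for $X\neq Y$.

An entry of $\Omega_X$ that is not identically zero is nonzero for a dense set of stresses $\Omega$, and these yield a dense set of forms $\nu$. So for $X\neq Y$, the stress $\Omega_X$ is supported on pairs that no pin motion strains. Let $H'$ be the graph of all such pairs within $Y$. Then $M(H';A,B)$ contains the pin. Each $\Omega_Y$ is a stress of $(H')^+$ with the same $\Phi_1,\Phi_2$ as $\Omega$, so $M(H';A,B)\subseteq M$. Thus $H'$ is a smaller counterexample.
\end{proof}

\subsection{Motions that strain a four-cycle}

Let $C$ be a $4$-cycle of vertex pairs of a graph $H$. A \emph{coupling} on $(H,C)$ consists of motions $h(z)$ of $H$ and stresses $\Omega(z)$ of $H+C$, depending linearly on a vector $z$, such that
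\begin{enumerate}
\item $\Omega(z)h(z)=0$ for all $z$;
\item the restriction of $\Omega(z)$ to $C$ ranges over a two-dimensional space;
\item the matrix $m(z)=\Omega(z)\circ\eps(h(z))$ is not identically zero.
\end{enumerate}

\begin{lemma}\label{lem:coupling}
No graph on fewer than $n$ vertices has a coupling.
\end{lemma}

\begin{proof}
Take a counterexample with fewest vertices. By (1), $m(z)$ is balanced, and it is supported on $C$. Its entries on $C$ are therefore $\pm$ one nonzero quadratic form in $z$. By (2), this form is a product $l_1l_2$ of independent linear forms. On each pair of $C$, the stress is proportional to one of $l_1,l_2$ and the strain to the other. Hence the strains on $C$ also range over a two-dimensional space. Stresses are orthogonal to strains, so every stress of $H+C$ is the sum of some $\Omega(z)$ and a stress of $H$. Such a sum annihilates $h(z)$.

Suppose that $H+C$ is globally rigid. Stresses of corank four are dense, so for every $z$ the form $h_i(z)$ is a linear function of $P_i$. The strain on a pair $ij$ is then a quadratic form in $p_i-p_j$. We obtain two independent quadratic forms on $\R^3$ that vanish on all edge directions of $H$. Now $H+C$ has two independent stresses, so it has at least six vertices. It is $4$-connected, so $H$ is connected. Five edges of a spanning tree of $H$ have generic directions, which lie on only one conic. This is a contradiction.

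So $H+C$ lies in a critical graph $\Gamma$ on the same vertex set. As $K_{5,5}$ has only one stress up to scale, $\Gamma$ is decomposable. By Lemma~\ref{lem:direct}(1), each component $\Omega_X(z)$ annihilates $h(z)$. Hence $m_X(z)=\Omega_X(z)\circ\eps(h(z))$ is balanced. For a maximal clique $X$, let $H_X$ be the graph of pairs in $X$ that no $h(z)$ strains. If an entry of $m_X(z)$ is identically zero, then one of its two linear factors is identically zero.

If $C$ lies in a maximal clique $Y$, then $m_X(z)=0$ for $X\neq Y$ by Lemma~\ref{lem:localise}. So $\Omega_Y(z)$ is a stress of $H_Y+C$ that agrees with $\Omega(z)$ on $C$. This is a smaller coupling.

Otherwise, by Lemma~\ref{lem:direct}(3), $\Gamma$ is a fold. Let its cliques be $X_1,X_2$ and its common triangle $\{s,s',s''\}$. We may write $C=t_1s't_2s''$ with $t_k\in X_k\setminus X_{3-k}$. The balance equations show that $m_{X_k}(z)$ is supported on the cycle $C_k=t_ks'ss''$, with entries $\pm$ those of $m(z)$. The entries of $\Omega_{X_1}(z)$ and $\Omega_{X_2}(z)$ on $ss'$ are opposite, and are proportional to $l_1$, say. Some pair of $C$ has stress proportional to $l_2$, and it lies in some $C_k$. Then $\Omega_{X_k}(z)$ gives a smaller coupling on $(H_{X_k},C_k)$.
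\end{proof}

\section{The structure of critical graphs}\label{sec:structure}

We now prove Theorem~\ref{thm:structure}. Choose an exceptional graph $G=(V,E)$ on $n$ vertices with as many edges as possible. Subject to this, maximise the number of pairs of vertices with equal neighbourhoods.

\subsection{Connectivity and counting}

\begin{claim}\label{cl:basic}
The graph $G$ is $4$-connected and sparse, and it has no simplicial vertex. Every proper rigid induced subgraph is complete.
\end{claim}

\begin{proof}
A graph that is not $4$-connected lies in a fold, and folds are not globally rigid. So $G$ is $4$-connected, and $n\geq6$.

Suppose that $v$ is simplicial. Adding a simplicial vertex of degree at least four does not affect global rigidity, so $G-v$ is critical. It is $4$-connected and contains $K_4$, so it is tame. Two cliques sharing four vertices have a globally rigid union, so $N(v)$ is a maximal clique of $G-v$. Adding $v$ to this clique preserves \eqref{eq:sparse}. In any induced subgraph, row $v$ of a stress can be cancelled by a stress on that clique. So $G$ is tame, a contradiction.

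Let $G[W]$ be rigid and not complete, with $W\neq V$, and let $C$ be a component of $G-W$. By Lemma~\ref{lem:collapse}, the neighbours of $C$ form a clique, and this clique separates $C$ from the rest of $W$. Neither side is complete, as there is no simplicial vertex. Take a noncongruent equivalent realisation, and replace it on one side by a congruent copy of $p$. The result contradicts \eqref{eq:critical}.

It follows that maximal cliques share at most two vertices, since $K_5$ minus an edge is rigid. Suppose that $G[N(v)]$ contains a circuit of the planar rigidity matroid that does not span a clique. Such a circuit is redundantly rigid in $\R^2$. Its cone is rigid, and therefore spans $V$. Then $G-v$ is $3$-connected and redundantly rigid in $\R^2$, so it is globally rigid in $\R^2$ by \cite{JJ}. Its cone $G$ is globally rigid, a contradiction.

Thus every such circuit lies in one maximal clique. For $X_1,\dots,X_t$ as in \eqref{eq:sparse}, the planar ranks of the cliques $X_k-v$ are therefore additive. This gives $\sum_k(2|X_k-v|-3)\leq2|\bigcup_k(X_k-v)|-3$, which is \eqref{eq:sparse}.
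\end{proof}

Let $S_0$ be the span of the stresses supported on bodies of $G$. Call a stress outside $S_0$ \emph{extra}.

\begin{claim}\label{cl:count}
Every proper induced subgraph of $G$ is tame, and $S_0$ has codimension one in the stress space. Every vertex has $\varphi(v)\geq5$, and if equality holds then $G-v$ has one degree of freedom. Finally,
\begin{equation}\label{eq:deficit}
 \sum_v\mu(v)\leq6n-10.
\end{equation}
\end{claim}

\begin{proof}
Suppose that some $G[U]$ with $U\neq V$ has a stress $\Omega$ that is not a sum of stresses on its cliques, and take $U$ minimal. Then $G[U]$ is not complete, so it lies in a critical graph $\Gamma$ on $U$. If $\Gamma=K_{5,5}$ then $G[U]=K_{5,5}$, contrary to Claim~\ref{cl:basic}. So $\Gamma$ is decomposable. By \eqref{eq:delta} and Lemma~\ref{lem:localise}, every $\Omega_X\circ\delta$ is zero. By \eqref{eq:critical}, $\Omega_X$ is a stress of $G[X]$. This contradicts the minimality of $U$.

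As $G$ is not tame, $S_0$ has codimension $s\geq1$. By Lemma~\ref{lem:local}, the rows at $v$ of the members of $S_0$ form a space of dimension $\deg v-\varphi(v)$. A stress with zero row at $v$ lies in $S_0$. Hence
\[
 r(G)-r(G-v)=\varphi(v)-s.
\]
By Lemma~\ref{lem:collapse} and Claim~\ref{cl:basic}, $G-v$ is not rigid, so $\varphi(v)\geq4+s$. Now \eqref{eq:sum} gives
\[
 (4+s)n\leq\sum_v\mu(v)\leq2(|E|-\dim S_0)=6n-12+2s.
\]
This forces $s=1$, and the remaining assertions follow.
\end{proof}

Call $v$ \emph{small} if $\varphi(v)=5$ and $t(v)\leq1$. Such a vertex either has degree five and lies in no body, or lies in one body and has two further edges. Every vertex with $\mu(v)<6$ is small. By \eqref{eq:deficit} there are at least ten such vertices, so $n\geq10$.

\subsection{Small vertices}

Let $v$ be small, and put $H=G-v$ and $x=p_v$. Let $q$ be equivalent but not congruent to $p$. We always choose $q$ within its congruence class so that its restriction $q_H$ is algebraic over the field generated by $p_H$ and the distances of $q_H$. Let $\F=\Q(p_H,q_H)$. Since $H$ has one degree of freedom, $\F$ has transcendence degree at most one over $\Q(p_H)$. Hence $x$ has transcendence degree at least two over $\F$.

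Call $v$ \emph{flat} if it has degree five and $N(v)$ is affine in $H$.

\begin{claim}\label{cl:dichotomy}
If $v$ is not flat, then $N(v)$ is the disjoint union of an edge $A=\{a_1,a_2\}$ and a clique $B$ with $|B|\geq3$. The edges $va_1,va_2$ lie in no body. We can choose $q$ to agree with $p$ on $B+v$ and to reflect $a_1,a_2$ in a plane $\Pi$. This plane is defined over $\F$ and contains $x$, but contains neither $p_{a_1}$ nor $p_{a_2}$.
\end{claim}

\begin{proof}
Suppose that $v$ lies in a body $B+v$. Choose $q$ to agree with $p$ on $B$, and hence at $v$. The other two neighbours $a_1,a_2$ move, by \eqref{eq:critical} and the maximality of the body. The point $x$ lies on both perpendicular bisectors. These planes are defined over $\F$, so they coincide. Then $a_1a_2$ is an edge by \eqref{eq:critical}.

Now suppose that $v$ has degree five and lies in no body. The point $x'=q_v$ satisfies \eqref{eq:attach} with $W=N(v)$. As $v$ is not simplicial, $q$ and $p$ are not congruent on $N(v)$. By the proof of Lemma~\ref{lem:collapse}, $x$ is not generic over $\F$. Thus the locus of $q_H$ over $\Q(p_H)$ is a curve. If $\lambda'$ is the dependency of $q$ on $N(v)$, then \eqref{eq:attach} gives
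\begin{equation}\label{eq:plane}
 -2x\cdot\sum\lambda'_ip_i+\sum\lambda'_i(\|p_i\|^2-\|q_i\|^2)=0.
\end{equation}

Suppose that this equation in $x$ is trivial. Then $\lambda'$ may be taken to be the dependency $\lambda$ of $p$ on $N(v)$. The quantities $\sum\lambda_iq_i$ and $\sum\lambda_i\|q_i\|^2$ are constant along the curve. Differentiating shows that the nontrivial motion of $(H,q_H)$ satisfies $\sum\lambda_ih_i=0$. This motion is nontrivial on $N(v)$ because $G$ is rigid. As $q$ is congruent to a generic realisation, $v$ is flat.

Otherwise \eqref{eq:plane} defines a plane $\Pi$ over $\F$, of which $x$ is a generic point. The affine solution $T$ of four of the equations \eqref{eq:attach} then satisfies $\|T(y)-q_i\|^2=\|y-p_i\|^2$ for all $y\in\Pi$ and $i\in N(v)$. Comparing quadratic terms shows that $T$ is an isometry on $\Pi$. After moving $q$ we may assume that it is the identity there. Each $q_i$ is now $p_i$ or its mirror image in $\Pi$. After reflecting $q$ if necessary, the set $B$ of fixed neighbours has at least three elements. By \eqref{eq:critical}, both $B$ and its complement $A$ in $N(v)$ are cliques. Since $v$ lies in no body, $|B|=3$.
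\end{proof}

For a small vertex that is not flat, let $\mathbf n$ be a unit normal to $\Pi$, and let $d_k\neq0$ be the signed distance of $p_{a_k}$ from $\Pi$. An extra stress $\Omega$ has $(\Omega_{va_1},\Omega_{va_2})\neq(0,0)$, since otherwise its row at $v$ would be a row of a member of $S_0$. As $\Omega$ kills $q-p$,
\begin{equation}\label{eq:ratio}
 \Omega_{va_1}d_1+\Omega_{va_2}d_2=0.
\end{equation}
A projective transformation of $p$ multiplies each $\Omega_{ij}$ by a product of weights at $i$ and $j$, and the weights at $a_1,a_2$ can be chosen independently. So the rational function $\Omega_{va_1}/\Omega_{va_2}$ is not constant. In particular, $d_1\neq d_2$.

\begin{claim}\label{cl:parity}
If $v$ is small and not flat, then the motion of $H$ that vanishes on $B$ restricts to $A$ as $(d_1\nu,d_2\nu)$ for some nonzero $\nu\in D$.
\end{claim}

\begin{proof}
Suppose not. Since $d_1\neq d_2$, no nonzero motion of $H$ vanishing on $B$ has velocities of the form $(d_1\gamma,d_2\gamma)$ on $A$. We adapt the degree argument of \cite{GHT}.

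Choose affinely independent points $x=x_1,x_2,x_3$ of $\Pi$, each generic in $\Pi$ over $\F$. Moving $v$ to $x_l$ in both $p$ and $q$ gives a generic realisation $p^l$ and an equivalent realisation. Let $K_l$ consist of the members of $K(G,p^l)$ that vanish on $B+v$, and put $K'=K_1\cap K_2\cap K_3$. The coordinates of $q-p$ lie in $K'$. By \eqref{eq:ratio}, every member of $K_l$ is proportional to $(d_1,d_2)$ on $A$. So the subspace $K_0\subset K'$ of functions vanishing on $A$ has codimension one.

Let $f,f'\in K_0$, and let $g^l$ be given by Lemma~\ref{lem:product} at $p^l$. Subtracting a trivial motion, we may assume that $g^l$ vanishes on $B+v$. Its values on $A$ then have the form $(d_1\gamma_l,d_2\gamma_l)$. The differences of the $g^l$ are motions of $H$, so they are zero by our supposition. The edge $va_1$ shows that the common vector $\gamma_l$ is orthogonal to all three vectors $p_{a_1}-x_l$. Hence it is zero, and $g^l$ has coordinates in $K_0$.

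It follows that the squared edge length map sends $p+(K_0\otimes\R^3)$ into the affine space spanned by its derivative at $p$. This derivative is injective because $G$ is rigid. We thus have a proper map between affine spaces of equal dimension, which is a local diffeomorphism at $p$. Suppose that $K_0\neq0$. Squared lengths are nonnegative, so the image misses an open set, and the degree modulo two is zero. Hence some second realisation in $p+(K_0\otimes\R^3)$ is equivalent to $p$. It agrees with $p$ on $N(v)+v$ and is not congruent to $p$, contrary to \eqref{eq:critical}.

So $K_0=0$, and $q=p+f\mathbf n$ for a scalar function $f$. Put $f'_i=f_i+2\mathbf n\cdot p_i$. Then $\delta_{ij}=(f_i-f_j)(f'_i-f'_j)$, so $G$ is the union of the cliques on the level sets of $f$ and of $f'$. Every vertex is nonsimplicial and has degree at least five. Its two level sets therefore have sizes at least two, with sum at least seven. Summing the reciprocals of these sizes over all vertices, we find at most $(\frac12+\frac15)n$ level sets in total. Hence $(\mathbf n\cdot p_i)_{i\in V}$ lies in a rational subspace of codimension at least $3n/10\geq3$. So $\mathbf n$ is orthogonal to three vectors $\sum c_ip_i$ with linearly independent rational coefficient vectors $c$. These three vectors span $\R^3$ by genericity, a contradiction.
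\end{proof}

\begin{claim}\label{cl:closed}
If $v$ is small, then every pair linked in $G-v$ is an edge.
\end{claim}

\begin{proof}
If $v$ is flat, then $N(v)$ stays affine when a linked pair is added to $H$. The claim follows from Lemma~\ref{lem:affine} and criticality.

Otherwise Claim~\ref{cl:parity} shows that $c=d_1/d_2$ is determined by the motion of $H$. So it is a rational function $c(p_H)$, invariant under isometries. Pairing this motion with an extra stress $\Omega$ gives $c=-\Omega_{va_2}/\Omega_{va_1}$. The same holds at $q$, where $\Omega$ is also a stress, so $c(q_H)=c(p_H)$. Since $x\in\Pi$, the point $q_H$ is transcendental over $\Q(p_H)$. Thus $c$ is constant along the locus of $q_H$, which is a curve of equivalent realisations. The derivative of $c$ along the motion of $H$ is therefore zero at $q_H$, and hence at every generic realisation.

We finish with Hendrickson's argument. Take a basis of $\cR(H)$ containing a triangle of $B$, and fix this triangle. The edge lengths of the basis are a regular value of its length map. So its equivalent realisations form a compact analytic curve, and the component through $p_H$ is a circle. All pairs linked in $H$ have constant length on this circle.

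Put $\ell_k=\|p_{a_k}-x\|^2$, keeping $x$ fixed. By Claim~\ref{cl:parity} and the previous paragraphs, $\ell_1-c\ell_2$ is constant near $p_H$, and hence on the whole circle. As $G$ is rigid, $\ell_2$ has nonzero derivative at $p_H$. It therefore takes the same value at another point of the circle. This gives a noncongruent equivalent realisation of $G$ that preserves the lengths of all pairs linked in $H$. Apply \eqref{eq:critical}.
\end{proof}

\begin{claim}\label{cl:flat}
Every small vertex is flat.
\end{claim}

\begin{proof}
Suppose that $v$ is small and not flat. At most seven vertices of $N(v)+v$ have $\mu<6$, since a vertex in a body of size at least six has $\mu\geq6$. So there is a small vertex $w\neq v$ not adjacent to $v$. The rank computation in Claim~\ref{cl:count}, applied in the tame graph $G-v$, shows that $J=G-v-w$ has three degrees of freedom.

A nontrivial motion of $J$ that was trivial on $N(v)$ would extend to the motion of $G-w$. By Claim~\ref{cl:closed}, $N(v)$ would then be a clique. So the motions of $J$ are determined by their restrictions to $N(v)$, and likewise to $N(w)$. Use any triangle of $B$ to define $M=M(J;A,B)$. Then $\dim M=3$, and $M$ contains no pin by Lemma~\ref{lem:pin}.

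Suppose that $w$ is flat. By Lemma~\ref{lem:affine}, row $v$ of an extra stress annihilates the motion of $G-w$. By \eqref{eq:ratio}, this motion restricts to an element of the pin with ratio $d_1:d_2$. So does the motion of $G-v$, by Claim~\ref{cl:parity}. The two are independent because $G$ is rigid. Thus $M$ contains the pin, a contradiction.

So $w$ is not flat. Let $A'=\{a'_1,a'_2\}$ and $B'$ be its sets from Claim~\ref{cl:dichotomy}. By Lemma~\ref{lem:contact}, $M_1=M\cap(D\times D)$ has dimension two. Represent a basis of $M_1$ by motions $h^1,h^2$ of $J$ that vanish on $B'$. For every generic position of $w$, the motion of $G-v$ gives a nonzero element of $M_1$ whose forms at $a_1'$ and $a_2'$ vanish at $P_w$. Hence the $2\times2$ matrix of linear forms $(h^l_{a'_k})$ has zero determinant. Such a matrix has a constant relation between its rows or between its columns.

A relation between $h^1$ and $h^2$ would give a nontrivial motion vanishing on $N(w)$, which is impossible. So $e_2h_{a'_1}=e_1h_{a'_2}$ throughout $M_1$, for some $(e_1,e_2)\neq(0,0)$. If $e_1e_2\neq0$, then $M(J;A',B')$ contains a pin, contrary to Lemma~\ref{lem:pin}. If $e_1=0$, say, then $a'_1$ is linked to all of $B'$ in $G-v$. By Claim~\ref{cl:closed}, the edge $wa'_1$ then lies in a body, contrary to Claim~\ref{cl:dichotomy}.
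\end{proof}

\subsection{Flat vertices}

The small vertices now all have degree five, lie in no body, and have $\mu=5$. Every other vertex has $\mu\geq6$. So there are at least ten flat vertices. If $v,w$ are distinct nonadjacent flat vertices, then
\begin{equation}\label{eq:transfer}
 N(v)\text{ is affine in }G-w.
\end{equation}
Indeed, $G$ has a stress whose row at $v$ is the dependency on $N(v)$, and this stress annihilates the motion of $G-w$ by Lemma~\ref{lem:affine}. That motion is nontrivial on $N(v)$ by Claim~\ref{cl:closed}.

For flat $v$, the set $N(v)$ has at most four common neighbours. Otherwise $v$ lies in a copy of the rigid graph $K_{5,5}$, which spans $V$ by Claim~\ref{cl:basic}. All ten vertices would then be flat, giving $G=K_{5,5}$. Call $v$ \emph{blocked} if $N(v)$ has exactly four common neighbours. The \emph{class} of $v$ is the set of vertices with neighbourhood $N(v)$.

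\begin{claim}\label{cl:exchange}
At most eight flat vertices are not blocked.
\end{claim}

\begin{proof}
It suffices to show that unblocked flat vertices $v,w$ in different classes are adjacent. An unblocked class has at most three vertices, and these have only five neighbours.

Suppose that $v,w$ are not adjacent, and that the class of $v$ is at least as large as that of $w$. Put $H=G-w$ and $N=N(v)$, and let $G'=H+v'$ be obtained by joining a new vertex $v'$ to $N$. Then $G'$ has as many edges as $G$, and more pairs of vertices with equal neighbourhoods. We show that $G'$ is exceptional, contrary to the choice of $G$.

Using \eqref{eq:transfer}, choose $U\supseteq N$ minimal such that $N$ is affine in $H[U]$. By Lemma~\ref{lem:affine}, $H[U]+v'$ lies in a critical graph $\Gamma$ on $U+v'$. Let $\Omega$ be a stress of $H[U]+v'$ whose row at $v'$ is the dependency $\lambda$ on $N$.

Suppose that $\Gamma$ is decomposable. We claim that only one component $\Omega_Y$ has a nonzero row at $v'$. For tame $\Gamma$ this is Lemma~\ref{lem:local}. For a fold it can fail only if the common triangle is $\{v',s,s'\}$ and $N$ meets both sides outside the triangle. Let $N_1$ be the smaller of these two parts of $N$, so $|N_1|\leq2$. Then $\sum_{i\in N_1}\lambda_iP_i$ lies in the span of $P_{v'},P_s,P_{s'}$. It does not depend on the generic point $P_{v'}$, so it lies in the span of $P_s,P_{s'}$. This is a dependency on at most four points, which is impossible.

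Thus $N+v'\subseteq Y$, and every $\Omega_X$ has zero diagonal entry at $v'$. Apply Lemma~\ref{lem:localise} to the strain matrices of the fields in Lemma~\ref{lem:affine}. It shows that, away from $v'$, the stress $\Omega_Y$ is supported on pairs linked in $H[U]$. These are edges by Claim~\ref{cl:closed}. So $\Omega_Y$ is a stress of $H[Y-v']+v'$ with row $\lambda$ at $v'$. Hence $N$ is affine in $H[Y-v']$, contrary to the minimality of $U$.

If $\Gamma=K_{5,5}$, then $H[U]+v'=K_{5,5}$, because this graph has a nonzero stress. Then $v$ is blocked, a contradiction. So $\Gamma$ is exceptional. The minimality of $n$ gives $U=V(H)$, and the maximality of $|E|$ gives $\Gamma=G'$.
\end{proof}

\begin{claim}\label{cl:terminal}
Every neighbour of a blocked vertex lies in a body or has degree at least seven.
\end{claim}

\begin{proof}
Let $v$ be blocked, put $N=N(v)$, and let $Z$ be the set of four common neighbours of $N$. There is a flat vertex $w\notin N\cup Z$. By \eqref{eq:transfer}, the motion of $G-w$ is given on $N\cup Z$ by the quadric through these nine generic points. This quadric contains no line joining two of them, so $N$ is an independent set. Hence the class $L\subseteq Z$ of $v$ consists of flat vertices. Put $m=|L|$.

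Suppose that some $u\in N$ lies in no body and has degree at most six, and choose $u$ of least degree. Write $N(u)=Z+y$ or $N(u)=Z+y+z$. We can choose a flat vertex $w\notin N\cup N(u)$. If $\deg u=6$, this is because no vertex of $N$ is flat. If $\deg u=5$, the only obstacle is that all ten vertices of $N\cup N(u)$ are flat. In that case take $w=y$, and replace $u$ by a vertex of $N$ not adjacent to $y$.

Put $J=G-L-u$. Let $\mathcal W$ be the space of fields on $J$, modulo trivial motions, whose strain vanishes on all edges and on all diagonal entries except possibly the one at $w$. This space does not depend on the positions of $L+u$. Normalise each $h\in\mathcal W$ so that $h_i=Q(P_i,\cdot)$ on the four vertices of $N-u$, with $Q$ symmetric. Then $h_i=-Q(P_i,\cdot)$ on $Z\setminus L$. So $Q$ belongs to the $(m+2)$-dimensional space $\mathcal Q$ of quadrics through the $8-m$ points of $(N-u)\cup(Z\setminus L)$.

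The map $h\mapsto Q$ from $\mathcal W$ to $\mathcal Q$ is surjective. Indeed, the motion of $G-w$, extended to $w$ as in Lemma~\ref{lem:affine}, gives an element of $\mathcal W$. Its quadric is the member of $\mathcal Q$ through the $m+1$ points of $L+u$. These quadrics span $\mathcal Q$ as the points vary.

Define linear forms $a=h_y+Q(P_y,\cdot)$ and, if $z$ exists, $b=h_z+Q(P_z,\cdot)$. Then
\begin{equation}\label{eq:ab}
 a(P_y)=Q(P_y,P_y),\qquad b(P_z)=Q(P_z,P_z).
\end{equation}
These are independent functionals on $\mathcal Q$. Extend $h$ by $Q(P_u,\cdot)$ at $u$ and by $-Q(P_i,\cdot)$ at $i\in L$, and pair its strain with an extra stress $\Omega$. The diagonal of $\Omega$ vanishes at flat vertices, so
\[
 \Omega_{uu}Q(P_u,P_u)+\Omega_{uy}a(P_u)+\Omega_{uz}b(P_u)=0,
\]
where the last term is omitted if $\deg u=5$. The coefficients are not all zero, since row $u$ of $\Omega$ is a nonzero dependency and $|Z|=4$. As $P_u$ is generic, the functionals $Q(\xi,\xi)$, $a(\xi)$, $b(\xi)$ on $\mathcal W$ are linearly dependent for every $\xi\in\R^4$.

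Take three general elements of $\mathcal W$, with forms $Q_k,a_k,b_k$, and regard the $Q_k$ as quadratic polynomials. Three general quadrics through at most seven generic points have finite intersection. So $Q_1,Q_2,Q_3$ is a regular sequence. If $\deg u=5$, then $Q_1a_2=Q_2a_1$, which forces $a_1=a_2=0$. This contradicts \eqref{eq:ab}.

So $\deg u=6$. In vector notation we have $\mathbf Q\cdot(\mathbf a\times\mathbf b)=0$. Every syzygy of a regular sequence is generated by the Koszul syzygies. Hence $\mathbf a\times\mathbf b=\mathbf Q\times\kappa$ for a constant vector $\kappa$. If $\kappa\neq0$, a change of basis gives
\[
 a_1b_2=a_2b_1,\qquad Q_k=\pm(a_kb_3-a_3b_k)\quad(k=1,2).
\]
The first equation gives a constant relation between the rows $(a_k,b_k)$, or between the two columns. Accordingly $Q_1$ and $Q_2$ are proportional, or they have a common linear factor. Both are impossible, so $\mathbf a\times\mathbf b=0$.

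Thus $a_1b_2=a_2b_1$ for any two elements of $\mathcal W$. If $a$ and $b$ were independent forms for some element, the map $h\mapsto(a,b)$ would have rank one, contrary to \eqref{eq:ab}. So they are always proportional, and the same identity shows that their ratio is constant. By \eqref{eq:ab}, we have $a+cb=0$ on $\mathcal W$ for some $c\neq0$.

We now restrict to motions of $J$. The graph $G-v$ is tame and has one degree of freedom. Its stresses vanish at $L+u$, so deleting the remaining $4m+1$ edges at these $m$ vertices lowers the rank by $4m+1$. Thus $J$ has $m+2$ degrees of freedom. A motion with $Q=0$ and $b=0$ extends to $G$, so it is trivial. By \eqref{eq:ab}, the motions with $b=0$ therefore embed in the $m$-dimensional space of members of $\mathcal Q$ through $P_y$ and $P_z$. Hence there are $i,j\in N-u$ for which $s_i=b(P_i)$ and $s_j=b(P_j)$ are independent functionals on the motions of $J$.

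For $k=i,j$, the strains on $kz$ and $ky$ are $s_k$ and $-cs_k$. So $J+ky+kz$ has a stress $\Omega^k$ with entries $1$ on $ky$ and $c$ on $kz$. For a motion $h$ of $J$ put
\[
 \Omega(h)=s_j(h)\,\Omega^i-s_i(h)\,\Omega^j.
\]
The matrix $\Omega(h)\circ\eps(h)$ is balanced, with entries $\pm cs_i(h)s_j(h)$ on the cycle $iyjz$. Extend $h$ to a smooth family of motions $h(p')$ with $s_i$ and $s_j$ constant. The terms involving $c(p')$ cancel, so $\langle\Omega(h),\eps(h(p'))\rangle=0$. Lemma~\ref{lem:diff} gives $\Omega(h)h=0$. This is a coupling on $J$, contrary to Lemma~\ref{lem:coupling}.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:structure}]
We redistribute the weights $\mu$. Each blocked vertex takes $1/5$ from each of its neighbours, which raises its weight to six. By Claim~\ref{cl:terminal}, none of these neighbours is flat.

One case needs a further transfer. Suppose that $u$ has degree seven, lies in no body, and has at least six blocked neighbours. A blocked class of size $m$ adjacent to $u$ comes with $4-m$ further common neighbours, which are adjacent to $u$ and are not flat. So the neighbours of $u$ must be two blocked classes of size three, and one vertex $y$ that is the fourth common neighbour for both. We let $u$ take $1/5$ from $y$.

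In this case $\deg y\geq8$. To see this, let $N,N'$ be the neighbourhoods of the two classes, and put $k=|N\cap N'|$. The two copies of $K_{4,5}$ together have $17-k$ vertices and $40-k$ edges. If $k\geq3$, their union has a nonzero stress. This stress is nonzero at a flat vertex, since the other edges form a star. So it is extra, and the union spans $V$ by Claim~\ref{cl:count}. But the union contains only six flat vertices. Hence $k\leq2$ and $\deg y\geq|N\cup N'|\geq8$.

Each vertex loses at most $1/5$ along each incident edge that lies in no body, and nothing along other edges. Let $b$ count the former edges at a vertex that is not flat. If the vertex lies in two or more bodies, then $\mu\geq b+6$ by \eqref{eq:phi}. If it lies in one body, then $b\geq3$ by Claims~\ref{cl:count} and~\ref{cl:flat}, and so $\mu\geq b+18/5\geq6+b/5$. If it lies in no body, then $\mu=b$. For $b\geq8$ we have $b\geq6+b/5$. For $b=7$ the net loss is at most one, and for $b=6$ there is no loss.

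Every vertex thus ends with weight at least six, except for the unblocked flat vertices, which have weight five. Claim~\ref{cl:exchange} gives $\sum\mu(v)\geq6n-8$. This contradicts \eqref{eq:deficit}, so there is no exceptional graph.
\end{proof}

\section{The matroid criterion}\label{sec:criterion}

Let $(E_1,E_2)$ be a partition of $E(G)\setminus F$. It is a separation of $\cR(G+F)/F$ exactly when every stress of $G+F$ is the sum of a stress on $E_1\cup F$ and a stress on $E_2\cup F$.

Given a family of bodies, a \emph{hinge} of a member is a pair of its vertices that also lies in another member.

\begin{lemma}\label{lem:leaf}
Every nonempty family of bodies in a tame graph $\Gamma$ has a member whose hinges form a test set.
\end{lemma}

\begin{proof}
Suppose not. Then the hinges of each member involve at least five vertices or form a $K_4$. Let $U$ be the set of all vertices of hinges. The members of the family induce distinct maximal cliques of $\Gamma[U]$, each of size at least four. Every $v\in U$ lies in at least two of them. If it lies in exactly two, then it meets only one hinge of each, so both are bodies of $\Gamma[U]$. In either case $\mu(v)\geq6$ in $\Gamma[U]$, contrary to \eqref{eq:count}.
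\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Suppose that $G$ is globally rigid. Then $G\neq K_{5,5}$ by \cite{Con91}, and $G+F$ is globally rigid and $4$-connected. Let $(E_1,E_2)$ be a separation of $\cR(G+F)/F$.

Consider a vertex $v$ that meets at most two pairs of $F$, and suppose that $va\in E_1$ and $vb\in E_2$. Choose two further neighbours $c_1,c_2$ of $v$ in $G+F$, including all its neighbours in $F$. Let $A$ be the set of vertices other than $c_1,c_2$ that are joined to $v$ by $E_1$. For any stress $\Omega$, equilibrium at $v$ of its summand on $E_1\cup F$ gives
\[
 \sum_{i\in A}\Omega_{vi}(p_i-p_v)\in\operatorname{span}\{p_{c_1}-p_v,\ p_{c_2}-p_v\}.
\]
This contradicts Theorem~\ref{thm:Cru} for the sets $A,\{c_1\},\{c_2\}$. So all edges at $v$ outside $F$ lie on one side of the separation.

Let $T$ be a set of four vertices containing the pairs of $F$. The edges meeting any one component of $G-T$ lie on one side. By $4$-connectivity, each component is adjacent to every vertex of $T$. Some vertex of $T$ meets at most two pairs of $F$, so all components use the same side. The ends of an edge of $G[T]-F$ also meet at most two pairs of $F$, so that edge lies on this side too. Hence the separation is trivial.

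Conversely, suppose that $G\neq K_{5,5}$ is not globally rigid. Choose a critical graph $\Gamma\supseteq G$ on the same vertex set, and apply Theorem~\ref{thm:structure}. If $\Gamma=K_{5,5}$, then $G$ is independent, so $\cR(G)$ is disconnected. If $\Gamma$ is a fold, let $F$ be its common triangle. The edges of $G-F$ in the two cliques give a separation. Both sides are nonempty because $G$ has no isolated vertices.

Finally let $\Gamma$ be tame. Call a family $\mathcal X$ of its bodies \emph{sufficient} if every stress of the union of $G$ and the complete graphs on the members of $\mathcal X$ is a sum of stresses supported on members of $\mathcal X$. The family of all bodies is sufficient. Choose a minimal sufficient family $\mathcal X$. If it is empty, then $G$ is independent and $\cR(G)$ is disconnected.

Otherwise Lemma~\ref{lem:leaf} gives a member $X$ whose hinges form a test set $F$. Put
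\[
 E_1=E(G[X])\setminus F,\qquad E_2=E(G)\setminus E(G[X]).
\]
The set $E_2$ is nonempty, since $X\neq V(G)$ and $G$ has no isolated vertices. Suppose that $E_1$ is empty. For any stress of the graph associated with $\mathcal X-X$, the component on $X$ is then supported on $F$, and so it is zero. Thus $\mathcal X-X$ is sufficient, contrary to minimality. Hence $E_1$ is nonempty.

For every stress of $G+F$, the component on $X$ is supported on $E_1\cup F$, and the sum of the other components is supported on $E_2\cup F$. So $(E_1,E_2)$ is a nontrivial separation of $\cR(G+F)/F$.
\end{proof}

\end{document}
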